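\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,parskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{assu}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title{The Critical H\"older Exponent for Stochastic Heat Equations Driven by Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exact Yamada--Watanabe exponent for the stochastic heat equation on $\R^d$ driven by $\alpha$-stable white noise with positive jumps, $1<\alpha<\min(2,1+2/d)$. Pathwise uniqueness holds for every nondecreasing $\gamma$-H\"older noise coefficient if and only if $\gamma\ge (d+2)(\alpha-1)/(2\alpha)$. Below this exponent even uniqueness in law can fail. As an application we prove strong existence and pathwise uniqueness for the equation of super-Brownian motion with $\alpha$-stable branching, in every dimension, for all $\alpha\le 1+2/(d+2)$ and slightly beyond.
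\end{abstract}

\section{Introduction}

This paper is concerned with the question of when a jump noise determines the solution of the equation that it drives. We study the stochastic Cauchy problem
\begin{equation}\label{SHE}
\begin{cases}
\partial_t u=\tfrac12\Delta u+b(u)+\sigma(u)\dot L, & t>0,\ x\in\R^d,\\
u(0,\cdot)=u_0.
\end{cases}
\end{equation}
Here $\dot L$ is a L\'evy space-time white noise, the main example being $\alpha$-stable noise without negative jumps, where $1<\alpha<\min(2,1+2/d)$. The drift $b$ is Lipschitz, and $\sigma$ is H\"older continuous of order $\gamma<1$.

The noise is the time derivative of a L\'evy process in $\mathscr S'(\R^d)$. Thus \eqref{SHE} is an evolution equation with multiplicative L\'evy noise in the dual of a nuclear space, of the form studied by Fonseca-Mora \cite{FM}. The uniqueness theorem of \cite{FM} needs a Lipschitz condition for each test function separately. The random field theory \cite{SLB,Chong,BCL} permits coefficients that act pointwise, but these are again Lipschitz. Branching particle systems, which are among the motivations for equations in $\mathscr S'$, lead to coefficients that are not. In particular, $\sigma(u)=u^{1/\alpha}$ describes the density of super-Brownian motion with $\alpha$-stable branching.

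Mytnik \cite{Myt} constructed nonnegative solutions for $\sigma(u)=u^\gamma$ and left their pathwise uniqueness open. Yang and Zhou \cite{YZ} proved pathwise uniqueness for $d=1$, nondecreasing $\sigma$, and a restricted range of parameters, which for $\gamma=1/\alpha$ is $\alpha<\sqrt5-1$. Also for $d=1$, uniqueness in law is treated in \cite{Maitra}, and existence for other non-Lipschitz coefficients in \cite{WYZ,Jim}. We know of no pathwise uniqueness theorem for H\"older coefficients when $d\ge2$, where solutions can be locally unbounded at fixed times \cite{MP03}.

The corresponding threshold is known in two other settings. For Gaussian white noise and $d=1$, Mytnik and Perkins \cite{MP11} proved pathwise uniqueness for $\gamma>3/4$, and Mueller, Mytnik and Perkins \cite{MMP} showed that it fails below $3/4$. For ordinary equations with one-sided stable noise and nondecreasing $\sigma$, Li and Mytnik \cite{LM} obtained the exponent $1-1/\alpha$. We prove that the threshold for \eqref{SHE} is
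\begin{equation}\label{gc}
\gamma_c=\frac{d+2}{2}\Big(1-\frac1\alpha\Big).
\end{equation}
Formally, this is $3/4$ for $(d,\alpha)=(1,2)$ and $1-1/\alpha$ for $d=0$. Our results go in three directions.
\begin{enumerate}
\item If the jumps are positive, $\sigma$ is nondecreasing and $\gamma\ge\gamma_c$, then \eqref{SHE} has a pathwise unique strong solution, and solutions satisfy a comparison principle (Theorem \ref{theoUnique}). The critical exponent is included, and only an upper bound on the tail of the L\'evy measure is needed.
\item If the noise is stable and $\gamma<\gamma_c$, the equation with $\sigma(u)=\operatorname{sgn}(u)|u|^\gamma$, $b=0$ and $u_0=0$ has a solution that almost surely vanishes on no open set (Theorem \ref{theoNonUnique}). For symmetric stable noise this persists up to an exponent larger than $\gamma_c$, so the positivity of the jumps in the first result is essential.
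\item The equation of stable super-Brownian motion has a pathwise unique nonnegative solution for $\alpha<\alpha_d$, where $\alpha_d>1+2/(d+2)$ (Theorem \ref{theoSuper}). In particular $\alpha_1>5/3$. For $\alpha$ slightly above $1+2/(d+2)$, nonnegative solutions are therefore unique although signed solutions are not.
\end{enumerate}

The proofs of uniqueness in \cite{MP11,YZ} combine the method of Yamada and Watanabe with regularity estimates for the difference $D$ of two solutions near its zeros. We use no regularity of paths. We regard $D$ as the solution of a linear equation with a large bounded coefficient and a small additional noise. A damped auxiliary equation converts that noise into a source of finite variation, and a linear equation that preserves positivity does not amplify such a source in mean. The use of damping is reminiscent of the generalized couplings of \cite{KS,Han}, which give uniqueness in law under nondegenerate noise.

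For non-uniqueness, \cite{MMP} follows individual positive and negative clusters. We instead add a small independent noise and show that its effect passes from each scale to the next. The step between scales applies a smoothed Tanaka formula to the masses of many disjoint cubes. The increasing parts of these formulas add up, whereas the martingale parts largely cancel.

The paper is arranged as follows. Section \ref{secPrelim} fixes the noise and the notion of solution, and Section \ref{secExist} contains the compactness argument by which all our solutions are constructed. Uniqueness is proved in Section \ref{secUnique} and non-uniqueness in Section \ref{secNon}. Section \ref{secSuper} treats super-Brownian motion.

\section{Preliminaries}\label{secPrelim}

\subsection{L\'evy White Noise and Stochastic Integrals}

\begin{assu}\label{assu}
Throughout, $d\ge1$, $1<\alpha<\min(2,1+2/d)$ and $0<\gamma<1$. The measure $\nu$ on $\R\setminus\{0\}$ satisfies $\nu(|z|>y)\le C_\nu y^{-\alpha}$ for all $y>0$. The coefficients satisfy
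\[
|b(x)-b(y)|\le C_b|x-y|,\qquad |\sigma(x)-\sigma(y)|\le C_\sigma|x-y|^\gamma,\qquad x,y\in\R,
\]
and initial conditions are bounded Borel functions. We fix $p$ such that
\[
\alpha<p<\min(2,\,1+2/d,\,\alpha/\gamma).
\]
\end{assu}

Observe that $0<\gamma_c<1$. The \emph{one-sided stable} case is $\nu(dz)=\alpha z^{-1-\alpha}\one_{\{z>0\}}dz$, and the \emph{symmetric stable} case is $\nu(dz)=\frac\alpha2|z|^{-1-\alpha}dz$. In both, $\nu(|z|>y)=y^{-\alpha}$.

On a filtered probability space satisfying the usual conditions, let $N$ be an $\{\F_t\}$-Poisson random measure on $\R_+\times\R^d\times(\R\setminus\{0\})$ with intensity $dt\,dx\,\nu(dz)$, and let $\widetilde N$ be its compensation. For a Borel set $B$ put
\[
L^B(dt,dx)=\int_Bz\,\widetilde N(dt,dx,dz),\qquad \nu_q(B)=\int_B|z|^q\nu(dz),
\]
and write $L$ when $B=\R\setminus\{0\}$. By Assumption \ref{assu},
\begin{equation}\label{tails}
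\nu_p(|z|\le y)\le Cy^{p-\alpha},\qquad \nu_q(|z|>y)\le C_qy^{q-\alpha}\quad(1\le q<\alpha).
\end{equation}
For predictable $H$ and $1\le q\le2$, the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{BDG}
\Exp\sup_t\Big|\int_0^t\!\!\iint H\,d\widetilde N\Big|^q\le C_q\,\Exp\iiint|H|^q\,\nu(dz)\,dx\,dt .
\end{equation}

\subsection{Weak and Mild Solutions}

Let $G(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}\one_{\{t>0\}}$, let $G^\lambda(t,x)=e^{-\lambda t}G(t,x)$, and let $Pu_0(t,x)=\int G(t,x-y)u_0(y)dy$. The kernel $G$ belongs to $L^q([0,T]\times\R^d)$ for $1\le q\le p$. We denote space-time convolution by $\star$, so that
\[
G\star(f\dot L)(t,x)=\int_0^t\!\!\int_{\R^d}G(t-s,x-y)f(s,y)\,L(ds,dy).
\]
We always take predictable versions of such fields. By \eqref{BDG}, applied separately to the jumps with $|z|\le1$ and $|z|>1$,
\begin{equation}\label{convBound}
\sup_{t\le T,\,x}\norm{G\star(f\dot L^B)(t,x)}_{L^q(\Omega)}\le C_{q,T}\sup_{t\le T,\,x}\norm{f(t,x)}_{L^p(\Omega)},\qquad 1\le q<\alpha .
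\end{equation}

\begin{defi}
A \emph{solution} of \eqref{SHE} is a predictable random field $u$ such that $\sup_{t\le T,x}\Exp|u(t,x)|^q<\infty$ for all $T<\infty$ and $q\in[1,\alpha)$, and such that for every $t>0$ and $x$, almost surely,
\[
u(t,x)=Pu_0(t,x)+G\star\big(b(u)+\sigma(u)\dot L\big)(t,x).
\]
It is \emph{strong} if it is adapted to the augmented filtration of $N$. \emph{Pathwise uniqueness} means that two solutions with the same filtration, noise and initial condition are modifications of each other.
\end{defi}

The integral exists because $\gamma p<\alpha$. By \eqref{BDG} and the continuity of translations in $L^1$ and $L^p$, a solution is continuous as a map from $(0,\infty)\times\R^d$ into $L^1(\Omega)$. By the stochastic Fubini theorem it is also a weak solution in $\mathscr S'(\R^d)$: for $\phi\in\mathscr S(\R^d)$ and $t>0$, almost surely,
\begin{equation}\label{weak}
\langle u(t),\phi\rangle=\langle u_0,\phi\rangle+\int_0^t\Big(\tfrac12\langle u(s),\Delta\phi\rangle+\langle b(u(s)),\phi\rangle\Big)ds+\int_0^t\!\!\int\phi\,\sigma(u)\,dL .
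\end{equation}

\section{Existence of Solutions}\label{secExist}

Let $N'$ be a second $\{\F_t\}$-Poisson random measure, independent of $N$ and with the same intensity, and let $L'$ be the associated noise. For $\eta\ge0$ we consider
\begin{equation}\label{pert}
u=Pu_0+G\star\big(b(u)+\sigma(u)\dot L+\eta\dot L'\big),
\end{equation}
with the same notion of solution. The following compactness argument is of a standard kind.

\begin{prop}\label{propCompact}
Let $\sigma_n$ be continuous functions with $|\sigma_n(x)|\le C(1+|x|^\gamma)$ that converge locally uniformly to $\sigma$. Let $0\le\eps_n\to0$ and $\eta_n\to\eta$. Suppose that $u_n$ solves \eqref{pert}, on some filtered space, with $(\sigma_n,L^{\{|z|>\eps_n\}},\eta_n)$ in place of $(\sigma,L,\eta)$.

Then $\sup_n\sup_{t\le T,x}\Exp|u_n(t,x)|^q<\infty$ for $q\in[1,\alpha)$, and a subsequence of $u_n$ converges in law in $L^1_{\rm loc}(\R_+\times\R^d)$ to a solution $u$ of \eqref{pert}. Along it, $\int_O|\sigma_n(u_n)|^\alpha\to\int_O|\sigma(u)|^\alpha$ in law for bounded Borel sets $O$. If two such sequences are driven by the same noises, a subsequence converges jointly in law to two solutions with the same filtration and noises.
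\end{prop}

\begin{proof}
Take $\max(1,\gamma p)<q<\alpha$ and put $S_n(t)=\sup_{s\le t,x}\norm{u_n(s,x)}_{L^q(\Omega)}$. By \eqref{convBound},
\[
S_n(t)\le C\Big(1+\int_0^tS_n(s)ds+S_n(t)^\gamma\Big),\qquad t\le T.
\]
Young's and Gronwall's inequalities give the moment bound. It follows from \eqref{BDG} that the maps $(t,x)\mapsto(u_n-Pu_0)(t,x)\in L^1(\Omega)$ are uniformly equicontinuous for $t\le T$. So on compact sets the $u_n$ are approximated in mean by their mollifications, uniformly in $n$. Hence they are tight in $L^1_{\rm loc}$.

Give point measures the vague topology. By Skorokhod's theorem we may assume that, along a subsequence, $(u_n,N_n,N_n')\to(u,N,N')$ almost surely, where $N_n,N_n'$ drive $u_n$. The independence of the noises after time $t$ from the restriction of the triple to $[0,t]$ passes to the limit. Thus $N,N'$ are Poisson random measures for the augmented filtration generated by the limit. Averaging over small cubes in the past gives a predictable version of $u$.

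Fix $(t,x)$. Since $\gamma p<\alpha$, uniform integrability shows that
\[
f_n=G(t-\cdot,x-\cdot)\sigma_n(u_n)\longrightarrow f=G(t-\cdot,x-\cdot)\sigma(u)
\]
in $L^1\cap L^p(\Omega\times\R_+\times\R^d)$. It also gives the convergence of $\int_O|\sigma_n(u_n)|^\alpha$.

Let $\Pi_m$ replace a function, on each dyadic cube of side $2^{-m}$ in $[2^{-m},m]\times[-m,m]^d$, by its average over the preceding cube in time, and by zero elsewhere. These operators are contractions of $L^1$ and $L^p$ that converge strongly to the identity. Choose compact sets $B_m\uparrow\R\setminus\{0\}$ with $\nu(\partial B_m)=0$. By \eqref{BDG}, the finite sums $\int\Pi_mf_n\,dL_n^{B_m}$ approximate the stochastic integral of $f_n$ in $L^1(\Omega)$, with an error that vanishes as $n\to\infty$ and then $m\to\infty$. For fixed $m$ they converge in probability to $\int\Pi_mf\,dL^{B_m}$. Hence the stochastic integrals converge.

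The other terms are handled in the same way, so \eqref{pert} holds for almost every $(t,x)$. Replacing $u$ by the right-hand side gives a solution. The proof for pairs is identical.
\end{proof}

If $\sigma_n$ is Lipschitz and $\eps_n>0$, Picard iteration in $L^q(\Omega)$, $q<\alpha$, produces a solution $u_n$ adapted to the noises. Taking mollifications of $\sigma$, we conclude that \eqref{pert} has a solution on some filtered space for every $\eta\ge0$.

\section{Pathwise Uniqueness}\label{secUnique}

In this section $\nu$ is concentrated on $(0,\infty)$. Our first main result is the following.

\begin{theo}[Existence and uniqueness]\label{theoUnique}
Suppose that $\sigma$ is nondecreasing and $\gamma\ge\gamma_c$. Then \eqref{SHE} has a strong solution, and pathwise uniqueness and uniqueness in law hold. If $u,v$ are solutions with the same filtration and noise, and with initial conditions $u_0,v_0$, then
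\begin{equation}\label{comparison}
\Exp\big(u(t,x)-v(t,x)\big)^+\le e^{C_bt}\,P\big((u_0-v_0)^+\big)(t,x),\qquad t>0,\ x\in\R^d.
\end{equation}
\end{theo}

We fix $T>0$ and use the norms
\[
\norm{f}_q=\Big(\Exp\int_0^T\!\!\int_{\R^d}|f(t,x)|^qe^{-|x|}\,dx\,dt\Big)^{1/q}.
\]
Note that $\norm f_1\le C\norm f_p$ and $\norm{G\star f}_1\le C\norm f_1$. In the next subsection, relations between fields hold almost everywhere on $\Omega\times[0,T]\times\R^d$.

\subsection{Estimates for Linear Equations}

The important feature of the next estimate is that it depends neither on $\eps$ nor on the size of $a$.

\begin{lemm}\label{lemmKato}
Let $\eps>0$, and let $a\ge0$ and $c$ be bounded predictable fields with $|c|\le C_b$. Let $F$ be a signed random measure with $\Exp|F|(dt,dx)\le f(t,x)\,dt\,dx$, where $\norm f_1<\infty$. Suppose that $Y_0$ is a bounded function, $Y$ is predictable, $\norm Y_1<\infty$, and
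\[
Y=PY_0+G\star\big(cY+aY\dot L^{(\eps,\infty)}+F\big).
\]
Then $\Exp Y^+\le e^{C_bt}P(Y_0^+)+G^{-C_b}\star f$.
\end{lemm}

\begin{proof}
Write $L^{(\eps,\infty)}=J-\mu\,dt\,dx$, where $\mu=\nu_1((\eps,\infty))<\infty$ and $J$ is a positive random measure with compensator $\mu\,dt\,dx$. Let $k=C_b+\mu\sup a$. The identity $G^k=G-kG^k\star G$ turns the equation into
\[
Y=e^{-kt}PY_0+G^k\star\big((k+c-\mu a)Y+aYJ+F\big).
\]
Both $k+c-\mu a$ and $aJ$ are nonnegative, so we may take positive parts term by term. Since $aY^+$ is predictable, the two terms containing $a$ cancel in expectation. Thus $y=\Exp Y^+$ satisfies
\[
y\le e^{-kt}P(Y_0^+)+G^k\star\big((k+C_b)y+f\big).
\]
The $n$-th convolution power of $G^k$ is $t^{n-1}G^k/(n-1)!$. Iterating the inequality and summing the exponential series proves the claim.
\end{proof}

\begin{prop}\label{propKey}
Let $u,v$ be solutions with the same filtration and noise, and put $D=u-v$, $D_0=u_0-v_0$. Suppose that
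\[
\sigma(u)-\sigma(v)=aD+r,
\]
where $a,r$ are predictable, $0\le a\le A$ for a constant $A\ge1$, and $\norm r_p<\infty$. Then
\begin{equation}\label{key}
\norm{\big(\Exp D^+-e^{C_bt}P(D_0^+)\big)^+}_1\le C\,A^{\gamma_c/(1-\gamma_c)}\norm r_p,
\end{equation}
where $C$ depends only on $d,\alpha,p,T,C_\nu$ and $C_b$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{A damped equation for the small jumps.} For $\lambda\ge1$ put $z_\lambda=\lambda^{-(d+2)/(2\alpha)}$. We have
\[
\int_0^T\!\!\int G^\lambda(t,x)^pe^{|x|}\,dx\,dt\le C\int_0^\infty e^{-p\lambda t}t^{-d(p-1)/2}dt=C\lambda^{(dp-d-2)/2}.
\]
By \eqref{BDG} it follows that
\[
\norm{G^\lambda\star(f\dot L^B)}_p\le C\nu_p(B)^{1/p}\lambda^{\frac d2-\frac{d+2}{2p}}\norm f_p .
\]
Since $\gamma_c-1=\frac d2-\frac{d+2}{2\alpha}$, \eqref{tails} gives a constant $C_1\ge1$ such that
\begin{equation}\label{twoBounds}
\norm{G^\lambda\star(f\dot L^B)}_p\le C_1\lambda^{\gamma_c-1}\norm f_p\ \text{ for }B\subseteq(0,z_\lambda],\qquad \nu_1((z_\lambda,\infty))\le C_1\lambda^{\gamma_c}.
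\end{equation}
Choose $\lambda=(2C_1A)^{1/(1-\gamma_c)}$ and $0<\eps<z_\lambda$, and consider the linear equation
\begin{equation}\label{eqR}
R=G^\lambda\star\Big((aR+r)\dot L^{(\eps,z_\lambda]}+\big(\sigma(u)-\sigma(v)\big)\dot L^{(0,\eps]}\Big).
\end{equation}
Its right-hand side is a contraction with constant $1/2$ on the predictable fields with finite norm $\norm\cdot_p$. So it has a solution. Since $\norm{\sigma(u)-\sigma(v)}_p<\infty$ and $\nu_p((0,\eps])\to0$, we have, as $\eps\to0$,
\begin{equation}\label{boundR}
\norm R_p\le2C_1\lambda^{\gamma_c-1}\norm r_p+o(1),\qquad \norm{aR+r}_p\le2\norm r_p+o(1).
\end{equation}

\textbf{Step 2.} \emph{The equation for $Y=D-R$.} By the stochastic Fubini theorem and the identity $G^\lambda=G-\lambda G\star G^\lambda$, we may replace $G^\lambda$ by $G$ in \eqref{eqR} if we add the drift $-\lambda R$. Subtract the result from the equation for $D$. The jumps in $(0,\eps]$ cancel, and we obtain
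\[
Y=PD_0+G\star\big(cY+aY\dot L^{(\eps,\infty)}+F\big),\qquad F=(c+\lambda)R+(aR+r)\dot L^{(z_\lambda,\infty)}.
\]
Here $c=(b(u)-b(v))/D$, with $c=0$ where $D=0$. Lemma \ref{lemmKato} applies with
\[
f=(C_b+\lambda)\Exp|R|+2\nu_1((z_\lambda,\infty))\,\Exp|aR+r|.
\]
As $D^+\le Y^++|R|$, the left-hand side of \eqref{key} is at most $\norm R_1+C\norm f_1$. By \eqref{twoBounds} and \eqref{boundR} this is at most $C\lambda^{\gamma_c}\norm r_p+o(1)$. Let $\eps\to0$.
\end{proof}

\subsection{Existence and Uniqueness of Strong Solutions}

\begin{proof}[Proof of Theorem \ref{theoUnique}]
For $0<h<1$ put
\[
a=\frac{\sigma(u)-\sigma(v)}{D}\one_{\{|D|>h\}},\qquad r=\big(\sigma(u)-\sigma(v)\big)\one_{\{0<|D|\le h\}}.
\]
Since $\sigma$ is nondecreasing, $0\le a\le(1+C_\sigma)h^{\gamma-1}$. Therefore the right-hand side of \eqref{key} is at most
\[
C\,h^{(\gamma-\gamma_c)/(1-\gamma_c)}\norm{\one_{\{0<|D|\le h\}}}_p .
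\]
The power of $h$ is bounded because $\gamma\ge\gamma_c$. The last factor tends to zero as $h\to0$, by dominated convergence. This proves \eqref{comparison} almost everywhere, and hence everywhere by continuity in $L^1(\Omega)$. Pathwise uniqueness follows.

For strong existence we use the argument of Gy\"ongy and Krylov \cite{GK}. On a given space, let $u_n$ be the approximations described after Proposition \ref{propCompact}, with $\eta_n=0$. By that proposition and pathwise uniqueness, every limit in law of $(u_n,u_m)$ as $n,m\to\infty$ is concentrated on the diagonal. So $u_n$ converges in probability in $L^1_{\rm loc}$. By the moment bounds and \eqref{BDG}, a version of the limit is a strong solution. Every solution coincides with this limit, whose law does not depend on the space.
\end{proof}

\section{Non-Uniqueness Below the Critical Exponent}\label{secNon}

In this section the noise is stable, $b=0$ and $u_0=0$. Put
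\[
\gamma_s=\frac{d+2}{\alpha\,\big(d+2-d(\alpha-1)\big)}\in(\gamma_c,1).
\]

\begin{theo}[Non-uniqueness]\label{theoNonUnique}
Suppose that the noise is one-sided and $\gamma<\gamma_c$, or that it is symmetric and $\gamma<\gamma_s$. Let $\sigma(0)=0$ and $|\sigma(x)|\ge c_\sigma|x|^\gamma$ for some $c_\sigma>0$. Then, on some filtered space, \eqref{SHE} has a solution $u$ such that almost surely $\int_O|u|>0$ for every nonempty open set $O\subseteq(0,\infty)\times\R^d$.
\end{theo}

Zero is also a solution, so both pathwise uniqueness and uniqueness in law fail. The nondecreasing coefficient $\sigma(x)=\operatorname{sgn}(x)|x|^\gamma$ shows that Theorem \ref{theoUnique} is sharp.

\subsection{A Smoothed Tanaka Function}

Let $\beta=1$ in the one-sided case, and let $\beta\in(\alpha-1,1)$ in the symmetric case. For $0<\eps\le1$ and a standard normal variable $\zeta$, define
\[
\psi(x)=\Exp|x+\eps\zeta|^\beta-\Exp|\eps\zeta|^\beta .
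\]
This function is smooth, even and strictly increasing on $\R_+$, and $\psi(0)=0$. Moreover $\eps^{-\beta}\psi(\eps x)$ does not depend on $\eps$. Since $\psi$ is $\beta$-H\"older and $|\psi'(x)|\le C(|x|+\eps)^{\beta-1}$,
\begin{equation}\label{psiInc}
|\psi(x+z)-\psi(x)|\le C\min\big(|z|^\beta,\ |z|(|x|+\eps)^{\beta-1}\big).
\end{equation}
Write
\[
\mathcal L_\pm\psi(x)=\int\big(\psi(x\pm z)-\psi(x)\mp z\psi'(x)\big)\nu(dz).
\]
The positivity in the next lemma is the one behind the Tanaka formula for symmetric stable processes; see \cite{SY}.

\begin{lemm}\label{lemmPsi}
We have $\mathcal L_\pm\psi\ge0$ and, with $C$ independent of $\eps$ and $x$,
\[
\int_{|z|\le1}\big(\psi(x\pm z)-\psi(x)\big)^2\nu(dz)\le C\big(1+\mathcal L_\pm\psi(x)\big).
\]
\end{lemm}

\begin{proof}
If $\beta=1$, then $\psi$ is convex and $1$-Lipschitz, and both claims are clear. In the symmetric case, the formula $|x|^\beta=c\int(1-\cos xw)|w|^{-1-\beta}dw$ gives
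\[
\mathcal L_\pm\psi(x)=c'\int\cos(xw)|w|^{\alpha-1-\beta}e^{-\eps^2w^2/2}dw=c''\,\Exp|x+\eps\zeta|^{\beta-\alpha},
\]
with positive constants, because $-1<\alpha-1-\beta<0$. Thus $\mathcal L_\pm\psi(x)\ge cX^{\beta-\alpha}$, where $X=|x|+\eps$. If $X\ge1$, the integral in the statement is bounded by \eqref{psiInc}. If $X<1$, it is at most
\[
CX^{2\beta-2}\nu_2(|z|\le X)+C\nu_\beta(|z|>X)\le CX^{\beta-\alpha}.\qedhere
\]
\end{proof}

\subsection{Passing From One Scale to the Next}

Consider a field
\begin{equation}\label{generalU}
u=G\star(g\dot L+g'\dot L'),
\end{equation}
where $g,g'$ are predictable and bounded in $L^p(\Omega)$ on each $[0,T]\times\R^d$. Put $\mathfrak a=|g|^\alpha+|g'|^\alpha$ and $\A(Q)=\int_Q\mathfrak a\,dt\,dx$. An atom $(t,x,z)$ of $N$ adds the mass $g(t,x)z$ to $u$, and an atom of $N'$ adds $g'(t,x)z$. The number of atoms in $Q$ whose mass exceeds $y$ in absolute value has compensator $y^{-\alpha}\A(Q)$.

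\begin{defi}
A \emph{cell of size $\ell$} is a set $Q=(t,t+\ell^2]\times(x+[-\ell,\ell]^d)$ with $t\ge0$. We say that $\mathbf P(\ell,m)$ holds if $\Prob(\A(Q)\ge m^\alpha\mid\F_t)\ge1/2$ almost surely for every such cell.
\end{defi}

\begin{prop}\label{propScale}
Let $0<\kappa<(d+2)/\beta$. There are $\rho>1$ and $K<\infty$, depending only on $d,\alpha,\beta,\gamma,\kappa$, with the following property. If $u$ is given by \eqref{generalU} and $\mathfrak a\ge K|u|^{\gamma\alpha}$, then $\mathbf P(1,\rho^{-\kappa})$ implies $\mathbf P(\rho,1)$.
\end{prop}

\begin{proof}
Let $\rho$ be a large multiple of $4$, and take $\eps=\rho^{-\kappa}$ in the definition of $\psi$. Constants without a subscript $\rho$ are independent of $\rho$, and all constants are independent of $K\ge1$. Fix a cell of size $\rho$ and translate the coordinates so that it is $Q=(0,\rho^2]\times[-\rho,\rho]^d$. All probabilities and expectations are conditional on $\F_0$ in these coordinates. Put
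\[
t_0=\rho^2/2,\qquad Q'=(t_0,\rho^2]\times[-\rho/2,\rho/2]^d .
\]
Let $\tau$ be the first time $t$ at which $\A(Q\cap((0,t]\times\R^d))=1$, with $\tau=\rho^2$ if there is none.

Divide $[-\rho/2,\rho/2]^d$ into $n=(\rho/4)^d$ cubes of side $4$ with centres $x_i$. Fix a smooth $\phi$ with $0\le\phi\le1$ that is supported in $(-2,2)^d$ and equals $1$ on $[-1,1]^d$. Let $\phi_i=\phi(\cdot-x_i)$ and
\[
M^i_t=\langle u(t_0),\phi_i\rangle+\int_{t_0}^t\!\int\phi_i\,(g\,dL+g'dL'),\qquad t\ge t_0.
\]
It\^o's formula gives $\psi(M^i_t)=\psi(M^i_{t_0})+\Gamma^i_t+Z^i_t$. Here $Z^i$ is the compensated sum of the jumps of $\psi(M^i)$, and by the scaling of $\nu$,
\[
\Gamma^i_t=\int_{t_0}^t\!\int\phi_i^\alpha\Big(|g|^\alpha\mathcal L_{\operatorname{sgn}g}\psi(M^i_s)+|g'|^\alpha\mathcal L_{\operatorname{sgn}g'}\psi(M^i_s)\Big)dx\,ds .
\]
This process is continuous, and it is nondecreasing by Lemma \ref{lemmPsi}. Let $\Psi=\sum_i\psi(M^i)$, $\Gamma=\sum_i\Gamma^i$, $Z=\sum_iZ^i$ and $I=\int_{t_0}^{\rho^2}\Psi_t\,dt$. We set $\Gamma=Z=0$ before $t_0$.

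\textbf{Step 1.} \emph{There is $c_0>0$ such that, with probability at least $1-C\rho^{-2}$,}
\begin{equation}\label{lower}
I+\Gamma_{\rho^2-1}\ge c_0\,\eps^\beta\rho^{d+2}.
\end{equation}
Fix $i$ and $t\in[t_0,\rho^2-2]$, and let $Q_0=(t,t+1]\times(x_i+[-1,1]^d)$. Count the atoms in $Q_0$ whose mass exceeds $\eps/8$ in absolute value. On $\{\A(Q_0)\ge\eps^\alpha\}$ their compensator reaches $8$, while the compensator stopped at the first such atom has mean at most $1$. By $\mathbf P(1,\eps)$ and Markov's inequality, such an atom exists with probability at least $3/8$ given $\F_t$. In that case
\[
\sup_{t\le s\le t+1}\psi(M^i_s)\ge\psi(\eps/16)=8c_1\eps^\beta
\]
for a constant $c_1>0$.

Let $E^i_t=\{\psi(M^i_t)+\Gamma^i_{t+1}-\Gamma^i_t\ge c_1\eps^\beta\}$. On $\{\psi(M^i_t)<c_1\eps^\beta\}$, stop the submartingale $\psi(M^i_s)$ when $\psi(M^i_t)+\Gamma^i_s-\Gamma^i_t$ reaches $c_1\eps^\beta$. Doob's inequality shows that the last display holds outside $E^i_t$ with conditional probability at most $1/8$. Hence $\Prob(E^i_t\mid\F_t)\ge1/4$.

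The variable $\chi_t=n^{-1}\sum_i\one_{E^i_t}\in[0,1]$ is $\F_{t+1}$-measurable. So the variables $\chi_t-\Exp(\chi_t\mid\F_t)$ are orthogonal at times that differ by at least $1$, and their integral over $[t_0,\rho^2-2]$ has second moment at most $\rho^2$. By Chebyshev's inequality, $\int_{t_0}^{\rho^2-2}\chi_t\,dt\ge\rho^2/16$ with probability at least $1-C\rho^{-2}$. Now \eqref{lower} follows from
\[
c_1\eps^\beta n\int_{t_0}^{\rho^2-2}\chi_t\,dt\le\int_{t_0}^{\rho^2-2}\big(\Psi_t+\Gamma_{t+1}-\Gamma_t\big)dt\le I+\Gamma_{\rho^2-1}.
\]

\textbf{Step 2.} \emph{There is a constant $A$ such that, outside an event of probability $1/8$,}
\begin{equation}\label{upper}
\A(Q)<1\quad\Longrightarrow\quad\Gamma_{\rho^2-1}\le A+2I .
\end{equation}
For $\lambda\ge1$ let $\tau_\lambda=\tau\wedge\inf\{t:\Gamma_t\ge\lambda\}$. The $\phi_i$ have disjoint supports, so each atom affects at most one $M^i$. Split $Z$ according to whether the jump of $M^i$ has size at most $1$ or more than $1$. Up to time $\tau_\lambda$, the first part has predictable quadratic variation at most $C(1+\lambda)$, by Lemma \ref{lemmPsi}. The second has expected variation at most $C\nu_\beta(|z|>1)$, by \eqref{psiInc}. Therefore
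\[
\Exp\sup_{t\le\tau_\lambda}|Z_t|\le C\sqrt\lambda .
\]
Suppose that $|Z_t|>(A+\Gamma_t)/2$ for some $t\le\tau$, and choose $j\ge0$ with $2^jA\le A+\Gamma_t<2^{j+1}A$. Then $t\le\tau_{2^{j+1}A}$ and $|Z_t|>2^{j-1}A$. This event thus has probability at most $C\sum_j(2^jA)^{-1/2}$, which is at most $1/8$ for large $A$.

Outside it, $\Gamma_t\le\Psi_t+|Z_t|$ gives $\Gamma_t\le A+2\Psi_t$ for all $t\le\tau$. If $\A(Q)<1$, then $\tau=\rho^2$, and integration over $[\rho^2-1,\rho^2]$ gives \eqref{upper}.

\textbf{Step 3.} \emph{For fixed $\rho$ and all large $K$, outside an event of probability $1/8$,}
\begin{equation}\label{small}
\A(Q)<1\quad\Longrightarrow\quad I\le1 .
\end{equation}
By \eqref{psiInc}, $\psi(x)\le C_\rho|x|$. The weak form of \eqref{generalU}, as in \eqref{weak}, therefore gives $I\le C_\rho\norm u_{L^1(Q')}$. On $\{\A(Q)<1\}$ the hypothesis and H\"older's inequality give
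\begin{equation}\label{lowNorm}
\norm u_{L^\gamma(Q)}\le C_\rho K^{-1/(\gamma\alpha)}.
\end{equation}
To pass to $L^1$, fix $q\in(1,\alpha)$ and put
\[
w=G\star\big(\one_Q\one_{\{s\le\tau\}}(g\dot L+g'\dot L')\big).
\]
Apply \eqref{BDG} with exponent $2$ to the jumps of this integral of size at most $1$, and with exponent $q$ to the others. This gives
\[
\Exp|w(t,x)|^q\le C\Big(1+\Exp\,G^\alpha\star\big(\one_Q\one_{\{s\le\tau\}}\mathfrak a\big)(t,x)\Big),
\]
where $G^\alpha$ denotes here the $\alpha$-th power of $G$. Since $G\in L^\alpha([0,\rho^2]\times\R^d)$, the definition of $\tau$ yields $\Exp\norm w_{L^q(Q)}^q\le C_\rho$. So $\norm w_{L^q(Q)}\le C_\rho$ outside an event of probability $1/8$.

On $\{\A(Q)<1\}$, the fields $u$ and $w$ have the same noise term in $Q$. Hence $H=u-w$ solves the heat equation in the interior of $Q$, in the sense of distributions and therefore classically. The local sup estimate for the heat equation, which holds for every positive exponent \cite{Moser}, gives $\sup_{Q'}|H|\le C_\rho\norm H_{L^\gamma(Q)}$. Together with \eqref{lowNorm} and the bound on $w$, this yields $\norm u_{L^q(Q')}\le C_\rho$. Interpolating with \eqref{lowNorm}, we get $\norm u_{L^1(Q')}\le C_\rho K^{-c}$ for some $c>0$. This proves \eqref{small}.

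\textbf{Step 4.} \emph{Choice of the constants.} Since $\eps^\beta\rho^{d+2}=\rho^{d+2-\kappa\beta}\to\infty$, we can choose $\rho$ so that $c_0\eps^\beta\rho^{d+2}>A+3$ and \eqref{lower} fails with probability at most $1/8$. Then choose $K$ as in Step 3. The statements \eqref{lower}, \eqref{upper} and \eqref{small} together exclude $\A(Q)<1$. Hence $\Prob(\A(Q)<1)\le3/8$.
\end{proof}

\subsection{Construction of a Nonzero Solution}

\begin{proof}[Proof of Theorem \ref{theoNonUnique}]
For $\kappa>d$ put $e(\kappa)=d+2-\kappa\alpha+(\kappa-d)\gamma\alpha$. Then $e(\kappa)<0$ if and only if
\[
\gamma<\frac{\kappa\alpha-d-2}{\alpha(\kappa-d)}.
\]
The right-hand side equals $\gamma_c$ at $\kappa=d+2$, and $\gamma_s$ at $\kappa=(d+2)/(\alpha-1)$. In either case we can therefore choose an admissible $\beta$ and $\kappa\in(d,(d+2)/\beta)$ with $e(\kappa)<0$. In particular $\kappa\alpha>d+2$. Take $\rho,K$ from Proposition \ref{propScale}, and choose $\ell_0>0$ with $c_\sigma^\alpha\ell_0^{e(\kappa)}\ge K$.

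Let $\eta>0$, and let $u_\eta$ solve \eqref{pert}. It has the form \eqref{generalU} with $\mathfrak a=|\sigma(u_\eta)|^\alpha+\eta^\alpha$. The map
\[
(t,x,z)\longmapsto\big(\ell^{-2}t,\ \ell^{-1}x,\ \ell^{-(d+2)/\alpha}z\big)
\]
preserves the intensity of the noise. So $\tilde u(t,x)=\ell^{d-\kappa}u_\eta(\ell^2t,\ell x)$ again has the form \eqref{generalU}, and for $\ell\le\ell_0$,
\[
\tilde{\mathfrak a}(t,x)=\ell^{d+2-\kappa\alpha}\mathfrak a(\ell^2t,\ell x)\ge c_\sigma^\alpha\ell^{e(\kappa)}|\tilde u(t,x)|^{\gamma\alpha}\ge K|\tilde u(t,x)|^{\gamma\alpha}.
\]
Applying Proposition \ref{propScale} to $\tilde u$, we find that for $u_\eta$ and every $\ell\le\ell_0$,
\[
\mathbf P\big(\ell,(\ell/\rho)^\kappa\big)\quad\Longrightarrow\quad\mathbf P\big(\rho\ell,\ell^\kappa\big).
\]
The left-hand statement holds for all sufficiently small $\ell$, because $\A(Q)\ge\eta^\alpha\ell^{d+2}$ and $\kappa\alpha>d+2$. By induction it holds for every $\ell\le\ell_0$. Neither $\rho$ nor $\ell_0$ depends on $\eta$.

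Let $O$ be a nonempty bounded open set and let $j\ge1$. For some $\ell\le\ell_0$, the set $O$ contains $j$ cells of size $\ell$ with disjoint time intervals. Successive conditioning gives
\[
\Prob\Big(\int_O\big(|\sigma(u_\eta)|^\alpha+\eta^\alpha\big)\ge(\ell/\rho)^{\kappa\alpha}\Big)\ge1-2^{-j}.
\]
By Proposition \ref{propCompact}, along some sequence $\eta\to0$ the fields $u_\eta$ converge in law to a solution $u$ of \eqref{SHE}. The inequality passes to the limit. Letting $j\to\infty$, we get $\int_O|\sigma(u)|^\alpha>0$ almost surely. Since $\sigma(0)=0$, it remains only to let $O$ run through a countable base.
\end{proof}

\section{Applications to Super-Brownian Motion with Stable Branching}\label{secSuper}

Let the noise be one-sided stable and let $u_0\ge0$. Apply Theorem \ref{theoUnique} to $\sigma(x)=(x^+)^\gamma$ and $b=0$, and compare with the zero solution. This shows that Mytnik's equation
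\begin{equation}\label{Mytnik}
\partial_tu=\tfrac12\Delta u+u^\gamma\dot L
\end{equation}
has a pathwise unique nonnegative strong solution whenever $\gamma_c\le\gamma<1$. For $\gamma=1/\alpha$ the condition reads $\alpha\le1+2/(d+2)$. In this case we can go further, because a nonnegative solution rarely takes small positive values.

\begin{theo}\label{theoSuper}
For every $d\ge1$ there is $\alpha_d>1+2/(d+2)$ with the following property. If $1<\alpha<\alpha_d$, $\gamma=1/\alpha$, and $u_0\ge0$ is bounded and integrable, then \eqref{Mytnik} has a nonnegative strong solution, and pathwise uniqueness holds among nonnegative solutions.
\end{theo}

We use two known facts. First, a nonnegative solution is the density of super-Brownian motion with branching mechanism $c_\alpha\theta^\alpha$, where $c_\alpha=\Gamma(2-\alpha)/(\alpha-1)$. Its Laplace transform is
\begin{equation}\label{Laplace}
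\Exp e^{-\theta u(t,x)}=\exp\Big(-\int u_0(y)V_\theta(t,x-y)\,dy\Big),
\end{equation}
where $\partial_tV_\theta=\frac12\Delta V_\theta-c_\alpha V_\theta^\alpha$ and $V_\theta(0)=\theta\delta_0$; see \cite{Fl,Myt,MP03}. Second, $V_\theta$ increases with $\theta$, and
\[
0\le V_\theta(t,x)\le\min\big(\theta G(t,x),\ C(t+|x|^2)^{-1/(\alpha-1)}\big)
\]
with $C$ independent of $\theta$; see \cite{BF}. The Feynman--Kac approach to small values of the density, used next, appears for binary branching in \cite{MMP17}.

\begin{lemm}\label{lemmSmall}
There is $\delta>0$ such that, for all $\alpha$ in a right neighbourhood of $1+2/(d+2)$, every nonnegative solution with $\gamma=1/\alpha$ and bounded integrable $u_0$ satisfies
\[
\Exp\big(h^{-1}u(t,x)\one_{\{u(t,x)\le h\}}\big)\le Ct^{-2}h^\delta,\qquad 0<t\le T,\ x\in\R^d,\ h>0 .
\]
\end{lemm}

\begin{proof}
Put $\theta=1/h$ and $\xi=\frac1{\alpha-1}-\frac d2\in(0,1]$. By \eqref{Laplace}, the left-hand side is at most
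\[
C\,\Exp\big(e^{-\theta u(t,x)}-e^{-2\theta u(t,x)}\big)\le C\int(V_{2\theta}-V_\theta)(t,y)\,dy .
\]
The bound on $V_\theta$ gives $\int V_\theta(t,y)dy\le Ct^{-\xi}$ for all $\theta$. It suffices to prove
\begin{equation}\label{goal}
\int(V_{2\theta}-V_\theta)(t,y)\,dy\le Ct^{-\xi}(\theta t^\xi)^{-\delta}
\end{equation}
for some $\delta\le1$, and we may assume $\theta t^\xi\ge1$.

Let $W$ be a Brownian motion started at $0$, and let $J=c_\alpha\int_0^tV_\theta(s,W_s)^{\alpha-1}ds$. By convexity, $V_{2\theta}-V_\theta$ solves a linear heat equation with killing rate at least $\alpha c_\alpha V_\theta^{\alpha-1}$. The Feynman--Kac formula thus gives
\begin{equation}\label{FK}
\theta\,\Exp e^{-J}=\int V_\theta(t,y)\,dy\le Ct^{-\xi},\qquad\int(V_{2\theta}-V_\theta)(t,y)\,dy\le\theta\,\Exp e^{-\alpha J}.
\end{equation}
Together with $V_\theta\le\theta G$, it also gives
\[
V_\theta(s,y)\ge\theta G(s,y)\exp\big(-C(\theta s^\xi)^{\alpha-1}\big).
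\]
For $s\ge\theta^{-1/\xi}$, apply this with $s^{-\xi}$ in place of $\theta$ and use monotonicity. We obtain $c_\alpha V_\theta(s,y)^{\alpha-1}\ge c_R/s$ for $|y|\le R\sqrt s$. Here $c_R>0$ can be chosen uniformly for $\alpha$ near $1+2/(d+2)$.

Hence $J$ is at least $c_R$ times the time spent in the ball of radius $R$ by the stationary Ornstein--Uhlenbeck process $U_r=e^{-r/2}W_{e^r}$ during an interval of length $S=\xi^{-1}\log(\theta t^\xi)$. On that interval the covariance operator of $U$ has norm at most $4$ and trace $dS$, so
\[
\Exp\exp\Big(\frac1{16}\int|U_r|^2dr\Big)\le e^{dS/8}.
\]
If $J<c_RS/2$, then $\int|U_r|^2dr\ge R^2S/2$. With $R^2=64+4d$ we conclude that $\Prob(J<c_RS/2)\le e^{-2S}$. By \eqref{FK},
\[
\theta\,\Exp e^{-\alpha J}\le Ct^{-\xi}e^{-(\alpha-1)c_RS/2}+\theta e^{-2S}.
\]
Since $e^{-S}\le(\theta t^\xi)^{-1}$, this proves \eqref{goal} with $\delta=\min(1,c_R/(d+2))$.
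\end{proof}

\begin{proof}[Proof of Theorem \ref{theoSuper}]
Only $\alpha$ slightly larger than $1+2/(d+2)$ remains. Let $u,v$ be nonnegative solutions with the same noise and initial condition, and let $0<h<1$. In Proposition \ref{propKey} take
\[
r=(u^\gamma-v^\gamma)\one_{\{u\vee v\le h\}},
\]
and let $a$ be the difference quotient on $\{u\vee v>h,\ u\ne v\}$ and zero elsewhere. Then $0\le a\le h^{\gamma-1}$. Since $\gamma p>1$, Lemma \ref{lemmSmall} gives
\[
\norm r_p^p\le Ch^{\gamma p}\int_0^T\min(1,t^{-2}h^\delta)\,dt\le Ch^{\gamma p+\delta/2}.
\]
As $p<2$, the right-hand side of \eqref{key} is at most $Ch^{(\gamma-\gamma_c)/(1-\gamma_c)+\delta/4}$. The exponent is positive for $\alpha$ close to $1+2/(d+2)$. Letting $h\to0$ proves pathwise uniqueness.

For strong existence, repeat the last part of the proof of Theorem \ref{theoUnique} with $\sigma_n(x)=\min(nx^+,(x^+)^\gamma)$. The approximations $u_n$ are nonnegative by Lemma \ref{lemmKato} applied to $-u_n$, and hence so are their limits.
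\end{proof}

\begin{rema}
Two questions are not settled here. We do not know whether Theorem \ref{theoSuper} holds for all $\alpha<\min(2,1+2/d)$. For symmetric noise, we do not claim that $\gamma_s$ is the threshold for uniqueness, although its formal value at $d=0$ is the sharp exponent $1/\alpha$ for ordinary equations \cite{Bass,BBC}.
\end{rema}

\begin{thebibliography}{99}

\bibitem{Bass} R. F. Bass, Stochastic differential equations driven by symmetric stable processes, \emph{S\'eminaire de Probabilit\'es XXXVI}, Lecture Notes in Math. 1801, Springer, 2003.

\bibitem{BBC} R. F. Bass, K. Burdzy, Z.-Q. Chen, Stochastic differential equations driven by stable processes for which pathwise uniqueness fails, \emph{Stochastic Process. Appl.} 111 (2004).

\bibitem{BCL} Q. Berger, C. Chong, H. Lacoin, The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency, \emph{Comm. Math. Phys.} 402 (2023).

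\bibitem{BF} H. Brezis, A. Friedman, Nonlinear parabolic equations involving measures as initial conditions, \emph{J. Math. Pures Appl.} 62 (1983).

\bibitem{Chong} C. Chong, Stochastic PDEs with heavy-tailed noise, \emph{Stochastic Process. Appl.} 127 (2017).

\bibitem{Fl} K. Fleischmann, Critical behavior of some measure-valued processes, \emph{Math. Nachr.} 135 (1988).

\bibitem{FM} C. A. Fonseca-Mora, Stochastic integration and stochastic PDEs driven by jumps on the dual of a nuclear space, arXiv:1706.01363.

\bibitem{GK} I. Gy\"ongy, N. Krylov, Existence of strong solutions for It\^o's stochastic equations via approximations, \emph{Probab. Theory Related Fields} 105 (1996).

\bibitem{Han} Y. Han, Exponential ergodicity of stochastic heat equations with H\"older coefficients, arXiv preprint, 2022.

\bibitem{Jim} J. J. Jim\'enez, Stochastic heat equations with non-Lipschitz coefficients driven by symmetric $\alpha$-stable L\'evy white noise, arXiv:2610.04895.

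\bibitem{KS} A. Kulik, M. Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, \emph{Ann. Probab.} 48 (2020).

\bibitem{LM} Z. Li, L. Mytnik, Strong solutions for stochastic differential equations with jumps, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011).

\bibitem{Maitra} S. Maitra, Weak uniqueness for the stochastic heat equation driven by a multiplicative stable noise, arXiv preprint.

\bibitem{Moser} J. Moser, On a pointwise estimate for parabolic differential equations, \emph{Comm. Pure Appl. Math.} 24 (1971).

\bibitem{MMP} C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\eps$-H\"older diffusion coefficients, \emph{Ann. Probab.} 42 (2014).

\bibitem{MMP17} C. Mueller, L. Mytnik, E. Perkins, On the boundary of the support of super-Brownian motion, \emph{Ann. Probab.} 45 (2017).

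\bibitem{Myt} L. Mytnik, Stochastic partial differential equation driven by stable noise, \emph{Probab. Theory Related Fields} 123 (2002).

\bibitem{MP03} L. Mytnik, E. Perkins, Regularity and irregularity of $(1+\beta)$-stable super-Brownian motion, \emph{Ann. Probab.} 31 (2003).

\bibitem{MP11} L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{SLB} E. Saint Loubert Bi\'e, \'Etude d'une EDPS conduite par un bruit poissonnien, \emph{Probab. Theory Related Fields} 111 (1998).

\bibitem{SY} P. Salminen, M. Yor, Tanaka formula for symmetric L\'evy processes, \emph{S\'eminaire de Probabilit\'es XL}, Lecture Notes in Math. 1899, Springer, 2007.

\bibitem{WYZ} Y. Wang, C. Yan, X. Zhou, Existence of weak solutions to stochastic heat equations driven by truncated $\alpha$-stable white noises with non-Lipschitz coefficients, arXiv:2208.00820.

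\bibitem{YZ} X. Yang, X. Zhou, Pathwise uniqueness for an SPDE with H\"older continuous coefficient driven by $\alpha$-stable noise, \emph{Electron. J. Probab.} 22 (2017).

\end{thebibliography}

\end{document}
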